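\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lfs}{\mathrm{lfs}}
\newcommand{\face}{\mathrm{face}}
\newcommand{\pert}{\mathrm{pert}}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\dist}{dist}

\title{A Time-Optimal Delaunay Refinement Algorithm\\ for Polyhedral Domains in Any Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute a size-optimal Delaunay mesh of bounded aspect ratio for a polyhedral domain, in any fixed dimension, in $O(m+h\log h)$ time. Here $m$ is the output size, and $h$ is the number of connected components of the graph of input vertices and edges. The domain may be non-convex, with holes, internal boundaries and acute angles, and is only required to admit some mesh of bounded aspect ratio. The running time is optimal.
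\end{abstract}

\section{Introduction}

A numerical simulation usually begins by cutting its domain into simplices. The simplices must respect the boundaries of the domain, they should be well shaped, and there should be few of them. Delaunay refinement achieves this by repeatedly inserting a point at the center of an empty ball that is too large. Chew \cite{Che89} proved the first quality guarantee for the method, and Ruppert \cite{Rup95} showed that the output size can also be kept within a constant factor of optimal. Shewchuk \cite{She98} treated three-dimensional inputs without acute angles, and Cheng and Poon \cite{CP06} allowed acute angles. Quadtrees offer another route to size-optimal meshes, in the plane \cite{BEG94} and for polyhedra in any dimension \cite{MV00}, although these meshes need not be Delaunay.

Running time was understood later. Following work of Miller \cite{Mil04}, Har-Peled and \"Ung\"or \cite{HU05} used a quadtree as a scaffold to refine a set of $n$ points in the plane in $O(n\log n+m)$ time, where $m$ is the output size. They asked for an extension to higher dimensions, and expected one to planar straight line graphs. Hudson and T\"urko\u{g}lu \cite{HT08} carried the quadtree approach to point sets in higher dimensions. Miller, Phillips and Sheehy \cite{MPS11} gave a comparison-based $O(n\log n+m)$ algorithm for point sets in any fixed dimension. For inputs with edges and facets, the best bound known to us is that of Sparse Voronoi Refinement, by Hudson, Miller and Phillips \cite{HMP06}. It meshes a box around a complex without acute angles in $O(n\log\Phi+m)$ time, where $\Phi$ is the ratio of the diameter to the smallest feature size. This bound can be quadratic in $n$ even when $m=O(n)$.

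In this paper we give a deterministic algorithm for polyhedral domains in $\R^d$ with running time
\[
O(m+h\log h),
\]
where $h\le n$ is the number of components of the graph of input vertices and edges. The time is thus $O(n\log n+m)$ in general, and \emph{linear} for a simple polygon or a polyhedron with a connected edge graph. Only the domain is meshed, so narrow gaps in its exterior are not paid for. We assume that the domain has a mesh of bounded aspect ratio, which is necessary for any quality guarantee. The output is a size-optimal Delaunay mesh of bounded aspect ratio, so it has no slivers. Except next to acute input angles, its radius-edge ratio is at most any prescribed $\beta>2^{(d-2)/2}$. In the plane, every angle is at least $\min\{30^\circ,\theta/2\}$ up to an arbitrarily small loss, where $\theta$ is the smallest input angle. For comparison, Chan \cite{Cha26} recently triangulated polygons with $h$ holes in deterministic $O(n+h\log h)$ time, with no quality requirement. We do not use polygon triangulation.

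Several ingredients come from earlier work. The scaffold is from \cite{BEG94,HU05}, and sampling the faces in order of dimension is from \cite{MTTWW96}. Splitting the edges evenly in advance is due to Chew \cite{Che89} and, in graded form, to Sastry \cite{Sas18}. Protective zones around acute angles appear in \cite{MMG01,CP06}. Avoiding slivers by perturbing away from circumspheres follows \cite{E00,Li03,BDG14}. We claim no record for the quality constants: Sastry approaches $30^\circ$ in the plane, with a better bound at small angles \cite{Sas18}, and approaches the ratio $2/\sqrt3$ for constrained Delaunay meshes in $\R^3$ \cite{Sas21}. Our contribution is the running time, at this level of generality. It rests on a quadtree built by walking along the input, and on a refinement rule that takes constant time per cell and recovers all input faces in every dimension.

Section~\ref{sec:back} gives the definitions. Section~\ref{sec:enc} reduces conformity to a local condition. Section~\ref{sec:ref} describes and analyzes the refinement, assuming that a sizing function is available. Section~\ref{sec:qt} implements it in optimal time and states the main result, Theorem~\ref{thm:main}. Section~\ref{sec:conc} lists what remains open.

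\section{Background}\label{sec:back}

A \emph{domain} $\Omega$ is the closure of a bounded connected open subset of $\R^d$, $d\ge2$, together with a partition into finitely many \emph{faces}. A $k$-face is a connected, relatively open subset of a $k$-flat, and the closure of each face must be a union of faces. Faces need not be convex. This covers planar straight line graphs and piecewise linear complexes, including internal boundaries and isolated vertices.

We write $H\le G$ if $H\subseteq\overline G$. The \emph{frontier} $\overline G\setminus G$ consists of faces of lower dimension, and $G$ is a component of $\aff G$ minus the frontier. The face containing $x$ is $\face(x)$, and $\Sigma_j$ is the union of the faces of dimension at most $j$. Thus $h$ is the number of components of $\Sigma_1$.

Each face is given by linear equations for its affine hull, and each edge also by its endpoints. Each $k$-face with $k\ge2$ comes with one $(k-1)$-face of its frontier and a direction leading from there into it. We use a real RAM with arithmetic, square roots and comparisons, and without the floor function.

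Two points \emph{see} each other if the segment between them lies in $\Omega$. Let $\rho$ be the shortest-path distance in $\Omega$, and put
\[
B(z,R)=\{y\in\Omega:\rho(z,y)<R\},\qquad D_j(x)=\rho(x,\Sigma_j),\qquad D_{-1}=\infty .
\]
The \emph{local feature size} $\lfs(x)$ is the infimum of the $R$ for which $B(x,R)$ meets two faces with disjoint closures.

A \emph{mesh} is a simplicial complex with union $\Omega$ in which every face of $\Omega$ is a union of open simplices. Its \emph{size} is its number of $d$-simplices. The \emph{aspect ratio} of a $d$-simplex is its diameter over its inradius, and its \emph{radius-edge ratio} is its circumradius over its shortest edge. The aspect ratio of a mesh is the largest among its $d$-simplices. A mesh is \emph{Delaunay} if, whenever two $d$-simplices share a facet, neither has a vertex strictly inside the circumsphere of the other. For convex $\Omega$ this means that it is a Delaunay triangulation of its vertices.

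For a face $H$ and a point $y$, let $y_H$ be the vector to $y$ from its orthogonal projection on $\aff H$. For $z\in H$, the \emph{tangent cone} of a face $G$ is
\[
T_HG=\{y: z+t(y-z)\in G\text{ for all small }t>0\}.
\]
For fixed $H$ these cones are disjoint, $T_HH=\aff H$, and $T_HG$ is empty unless $H\le G$. By induction on $\dim G$, the face $G$ agrees near $z$ with $T_HG$, and this cone is invariant under translations along $H$. Hence it does not depend on $z$, and
\begin{equation}\label{eq:T}
\text{whether $y\in T_HG$ depends only on $y_H$, up to positive scaling.}
\end{equation}

A face $H$ is \emph{sharp} if, for some $G\ge H$, an open ray that issues from a point of $T_HG$ orthogonally to $G$ starts in a cone $T_HG'$ and later leaves it. This is a local form of the usual notion of an acute input angle. In the plane, the sharp faces are the vertices at which two edges enclose an angle of less than $90^\circ$ inside $\Omega$. A box with isolated points in its interior has no sharp faces.

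A ball $B(z,R)$ with $z\in H$ is \emph{conical} if each of its points $y$ lies in $T_H\face(y)$.

\begin{lemma}\label{lem:cone}
Let $B=B(z,R)$ be conical, with $z$ in a $j$-face $H$. Then $G\cap B=\{y\in T_HG:|y-z|<R\}$ for every face $G$. Moreover, $\rho(z,y)=|y-z|$ on $B$, and $D_j(y)=|y_H|$ on $B(z,R/2)$.
\end{lemma}

\begin{proof}
One inclusion is the definition. Conversely, let $y\in T_HG$ with $0<|y-z|<R$. The segment $(z,y]$ lies in $T_HG$ and starts in $G$. Its first point outside $G$ would belong to $B$, and hence to two different cones. So $(z,y]\subseteq G$, which proves the first two claims. A point of $B(z,R/2)$ therefore sees its projection on $\aff H$, and this projection lies in $H$. The last claim follows since $\Sigma_j\cap B\subseteq H$.
\end{proof}

\begin{defn}
A \emph{sizing function} with constant $K\ge1$ is a positive function $f$ on $\Omega$ such that $|f(x)-f(y)|\le|x-y|$ and, for every $z$ in a $j$-face, the ball $B(z,\min\{f(z),D_{j-1}(z)/K\})$ is conical. We put $L=(10K+1)^d$.
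\end{defn}

\begin{lemma}\label{lem:anchor}
Let $p\in\Omega$ and $0<t\le f(p)/(11L)$. There are a face $H$, of some dimension $j$, a point $z\in H$ and a radius $R\in[t,Lt]$ such that $B(z,10R)$ is conical and
\[
p-z=p_H,\qquad \rho(p,z)=|p-z|=D_j(p)\le R,\qquad D_{j-1}(p)\ge10R .
\]
\end{lemma}

\begin{proof}
Take the least $j$ for which $D_j(p)\le R:=(10K+1)^{d-j}t$, and let $z$ be a point of $\Sigma_j$ nearest to $p$. Then $D_{j-1}(p)>(10K+1)R$, so $D_{j-1}(z)>10KR$. Also $f(z)\ge f(p)-R\ge10R$. Hence $z$ lies in a $j$-face and $B(z,10R)$ is conical. The rest is Lemma~\ref{lem:cone}.
\end{proof}

We call $(H,z,R)$ an \emph{anchor} of $(p,t)$. Every face meeting $B(p,t)$ has $H$ in its closure, so
\begin{equation}\label{eq:lfs}
f(p)\le 11L\cdot\lfs(p).
\end{equation}

\section{Encroaching Points vs.\ Conforming Meshes}\label{sec:enc}

Let $P\subset\Omega$ be a finite set containing the vertices of $\Omega$. Put $g(x)=\rho(x,P)$, and let $N(x)$ be the set of points of $P$ at which this distance is attained.

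\begin{defn}
A point $p\in\Omega$ \emph{encroaches} if there is a \emph{witness} $x\in\Omega$ such that $0<|x-p|\le g(x)$ and the open segment $(x,p)$ lies in a face other than $\face(x)$. The set $P$ is \emph{protected} if none of its points encroaches.
\end{defn}

Insertions only decrease $g$. So a protected set stays protected when we add a point that does not encroach.

\begin{lemma}\label{lem:near}
Let $P$ be protected and $x\in\Omega$. Then $[x,p)\subseteq\face(x)$ for all $p\in N(x)$. For $y\in\Omega$ close enough to $x$, the set $N(y)$ consists of the points of $N(x)$ nearest to $y$ in the Euclidean metric.
\end{lemma}

\begin{proof}
A shortest path from $x$ to $p\ne x$ is polygonal. Let $(w,p)$ be its longest final open segment that lies in a single face $G$. Since $|w-p|=g(w)$ and $P$ is protected, $w\in G$. If $w\ne x$, the path bends at $w$, arriving from some cone $T_GG'$ and leaving along $G$. By \eqref{eq:T} the corner can be cut inside that cone, which is impossible. So $w=x$.

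For $y$ close to $x$ we have $N(y)\subseteq N(x)$, so it remains to show that $y$ sees every $p\in N(x)$. Let $F=\face(x)$ and $G=\face(y)$. By \eqref{eq:T}, $[y,p)\subseteq T_FG$. Fix a small ball about $p$ in which all faces are cones with apex $p$. The face $G$ agrees with $T_FG$ near any compact part of $[x,p)$. So, for $y$ close to $x$, the segment $[y,p)$ stays in $G$ until it has entered that ball, and then stays in $G$ up to $p$.
\end{proof}

The next lemma is standard for convex domains. We prove it in general because points on opposite sides of an exterior gap may lie in each other's circumspheres.

\begin{lemma}\label{lem:mesh}
Suppose that $P$ is protected and every $N(x)$ is affinely independent. Then the simplices spanned by the subsets of the sets $N(x)$, $x\in\Omega$, form a Delaunay mesh of $\Omega$.
\end{lemma}

\begin{proof}
Call a subset of $N(x)$, for $x\in F$, a simplex \emph{of $F$}. It lies in $\aff F$. We show by induction on $k$ that the $k$-simplices of each $k$-face tile its closure, and that the simplices of the faces in $\Sigma_k$ form a simplicial complex with union $\Sigma_k$. The case $k=0$ is clear. Fix a $k$-face $F$ and work inside $\aff F$.

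\emph{Every simplex $\sigma$ of a face $H\le F$ is a subset of a $k$-simplex of $F$.} Moving slightly from $H$ into $F$, orthogonally to $H$, does not change $N$. So we can choose $x\in F$ with $N(x)\supseteq\sigma$ and $N(x)$ maximal. Suppose that $|N(x)|\le k$, and let $c$ be the circumcenter of $N(x)$ in its affine hull. Move $x$ straight away from $c$, orthogonally to that hull. By Lemma~\ref{lem:near} and maximality, $N$ stays the same until we reach a point $x'\neq c$ in a frontier face $H'$. Now $N(x)\subseteq N(x')\subset\aff H'$, so the line $cx'$ lies in $\aff H'$. Then the points just before $x'$ lie in $H'$, a contradiction.

\emph{Tiling.} Fix $k$ affinely independent points $\sigma$ of $P\cap\aff F$. Let $\ell$ be the line of points equidistant from them, regarded as vertical, and let $c=\ell\cap\aff\sigma$. By Lemma~\ref{lem:near}, the set $\{y\in\ell\cap F:N(y)=\sigma\}$ is a union of disjoint open intervals, whose ends are of two kinds.
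\begin{itemize}
\item The ends in $F$ are exactly the circumcenters of the $k$-simplices $\sigma\cup\{q\}$ of $F$. Such a point is an upper end if $q$ is above $\sigma$, and a lower end if $q$ is below.
\item An end outside $F$ lies in a frontier face $H$ with $\sigma\subset\aff H$. So it equals $c$, and it occurs exactly when $\sigma$ is a simplex of a $(k-1)$-face $H\le F$. It is a lower end if $F$ lies above $H$, and an upper end if $F$ lies below $H$. Both may happen.
\end{itemize}
There are as many upper ends as lower ends. Hence the number of $k$-simplices of $F$ on the upper side of $\sigma$, minus the number on its lower side, is zero unless $\sigma$ is a simplex of a frontier face. In that case it equals the jump of the indicator function of $F$ across that face. The $(k-1)$-faces are tiled by their simplices. So the number of $k$-simplices of $F$ covering a point has the same jump as the indicator of $F$, at a generic point of any hyperplane. Both functions vanish far away, so they agree almost everywhere, and the $k$-simplices tile $\overline F$. We also see that each of their facets is either a simplex of a frontier face or is shared with a $k$-simplex of $F$ on its other side.

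\emph{The complex.} Let $w$ lie in a $k$-simplex $\tau$ of $F$, and let $\tau_w$ be the subsimplex of $\tau$ with $w$ in its relative interior. Follow generic paths from $\tau$ inside a tiny ball about $w$. Crossing a shared facet does not change $\tau_w$. So either we meet a simplex of a frontier face, and $\tau_w$ belongs to the complex on $\Sigma_{k-1}$, or we cover the ball, and $\tau_w$ is the same for all $k$-simplices of $F$ containing $w$. For $w\in F$ the second case holds. For $w$ on the frontier, let $\sigma$ be the simplex of the complex on $\Sigma_{k-1}$ with $w$ in its relative interior. It is a simplex of $\face(w)$, and so a subset of a $k$-simplex of $F$. Hence $\tau_w=\sigma$ in both cases. Thus each point of $\Sigma_k$ lies in the relative interior of exactly one simplex, which completes the induction.

Finally, let two $d$-simplices share a facet $\sigma$, and let $x^+$ and $x^-$ be the circumcenters of the upper and the lower one. The intervals on $\ell$ are either $(x^-,x^+)$, or $(x^-,c)$ and $(c,x^+)$. In both cases $x^-$ is below $x^+$, which is the Delaunay condition.
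\end{proof}

\section{Refinement Using a Sizing Function}\label{sec:ref}

Fix a sizing function $f$ with constant $K$, and a bound $\beta>2^{(d-2)/2}$. The algorithm makes two passes. The first samples all faces densely, except that points of higher-dimensional faces are kept out of a \emph{moat} around each $\Sigma_j$. The moats narrow quickly as $j$ grows, and this makes the sample protected even at acute angles. The second pass fills the moats wherever this is safe.

Put $C=2^d+1$ and $\gamma=(100CL)^{-2}$. The moat widths are
\[
r_0=1,\qquad r_{j+1}=\gamma r_j^6\quad(0\le j<d).
\]
The spacings $\delta_1<\dots<\delta_d=r_d/4$ satisfy
\[
\delta_2=(1+\eta)\delta_1,\qquad \delta_{k+1}=(1+\eta)\sqrt2\,\delta_k\quad(k\ge2),
\]
where $\eta>0$ is small enough that $\delta_d<\beta\delta_1$. All these are measured in the local unit $u=\eps f$. The constant $\eps>0$ is chosen last, and $o(1)$ denotes a quantity that tends to zero with $\eps$, uniformly in the input.

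Each argument below takes place within distance $O(u(p))$ of one point $p$, with a constant independent of $\eps$. \emph{We then take $u(p)$ as the unit of length.} At all points involved, $u=1+o(1)$ and $f\ge1/(2\eps)$. In particular, Lemma~\ref{lem:anchor} applies to every bounded $t$.

New points come from a set of \emph{candidates}, constructed in Section~\ref{sec:impl}, with the following properties.
\begin{itemize}
\item[(C1)] The candidates on an edge cut it into pieces of length $(\delta_1+o(1))u$.
\item[(C2)] For $k\ge2$, each candidate $c$ in a $k$-face has $D_{k-1}(c)\ge\sqrt\eps\,u(c)$. Each $y$ in a $k$-face with $D_{k-1}(y)\ge2\sqrt\eps\,u(y)$ has a candidate $c$ in its face with $\rho(y,c)\le\eps u(y)$.
\item[(C3)] The number of candidates and vertices within Euclidean distance $f(x)$ of any $x\in\Omega$ is bounded by a constant, which may depend on $\eps$.
\end{itemize}
A candidate on an edge is \emph{needed} if it has not been used yet. A candidate $c$ in a $k$-face, $k\ge2$, is \emph{needed} if it is the center of a large empty ball, that is, if $g(c)\ge\delta_ku(c)$.

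A candidate $c$ is perturbed before insertion. Consider the nonempty affinely independent sets $\sigma$ of current points within Euclidean distance $f(c)$ of $c$. By (C3) there are at most $J$ of them, for a constant $J$. Let $c_\sigma$ and $R_\sigma$ be the center and radius of the smallest sphere through $\sigma$. Place $2J+1$ points at spacing $a=\eps u(c)/J$ on a line in the flat of $\face(c)$, centered at $c$. They lie in $\face(c)$, by (C1), (C2) and Lemma~\ref{lem:cone}. Let $\pert(c)$ be one of these points $p$ that satisfies
\begin{equation}\label{eq:pow}
\bigl|\,|p-c_\sigma|^2-R_\sigma^2\,\bigr|\ge a^2/2\qquad\text{for all }\sigma .
\end{equation}
Such a point exists. Along the line, $|p-c_\sigma|^2-R_\sigma^2$ is a monic quadratic, so its second divided difference at any three points is $1$. Thus each $\sigma$ excludes at most two of the points.

\begin{algorithm}[t]
\caption{\sc Moat Refinement}\label{alg}
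\begin{algorithmic}
\STATE Let $P$ be the set of vertices of $\Omega$.
\FOR{$k=1,\dots,d$ and every candidate $c$ in a $k$-face (first pass)}
\STATE Insert $\pert(c)$ if $c$ is needed and $D_i(c)\ge(r_i-r_d)u(c)$ for all $i<k$.
\ENDFOR
\FOR{$k=1,\dots,d$ and every candidate $c$ in a $k$-face (second pass)}
\STATE Insert $\pert(c)$ if $c$ is needed and $\pert(c)$ does not encroach.
\ENDFOR
\STATE Output the mesh of Lemma~\ref{lem:mesh}.
\end{algorithmic}
\end{algorithm}

\subsection{Proof of Correctness}

We first study $P$ at the end of the first pass of Algorithm~\ref{alg}. Every $p\in P$ then satisfies
\begin{equation}\label{eq:moat}
D_i(p)\ge r_i-2r_d\ge r_i/2\qquad\text{for all }i<\dim\face(p).
\end{equation}
Define the \emph{depth} $\Delta(y)$ as the largest of $0$ and the numbers $r_i-D_i(y)$ with $i<\dim\face(y)$. Then
\begin{equation}\label{eq:dense}
\Delta(y)=0\quad\text{implies}\quad g(y)\le r_d .
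\end{equation}
Indeed, unless $y$ is a vertex, (C1) and (C2) give a candidate in its face within distance $r_d/4$. This candidate passes the moat test. So it was inserted, or it already had a point of $P$ within $r_d/4+o(1)$.

\begin{lemma}\label{lem:turn}
Let $0\le l<d$ and $y\in\Omega$, and if $l>0$ suppose that $D_{l-1}(y)\ge r_{l-1}/2$.
\begin{itemize}
\item[(i)] If $D_l(y)<2r_l$, then a point $w\in\Sigma_l$ nearest to $y$ lies in an $l$-face, and $B(w,10r_l)$ is conical.
\item[(ii)] Let $z$ lie in a face $H$ and let $y'\in\Omega$, with $\rho(y,z),\rho(y,y')\le r_l$. Suppose that $y-z$ and $y'-z$ are orthogonal to $H$, and $|y'-z|\ge|y-z|$. Then $D_l(y')\ge\min\{D_l(y),r_l\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) holds because $D_{l-1}(w)\ge10Kr_l$. Part (ii) is trivial if $D_l(y)\ge2r_l$. Otherwise take $w$ from (i), and let $E=\face(w)$. The points $y,y',z$ lie in $B(w,5r_l)$. So $E\le H$, and at $y$ and $y'$ the function $D_l$ is the distance to $\aff E\subseteq\aff H$. The claim follows from Pythagoras' theorem.
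\end{proof}

\begin{lemma}\label{lem:push}
Every $y\in\Omega$ satisfies $g(y)\le2^d\Delta(y)+r_d\le C$.
\end{lemma}

\begin{proof}
We push $y$ out of the moats, for $i=0,1,\dots,\dim\face(y)-1$ in turn. Suppose that $D_l(y)\ge r_l$ for all $l<i$, while $D_i(y)<r_i$. By Lemma~\ref{lem:turn}(i), a nearest point $z\in\Sigma_i$ is the center of a conical ball of radius $10r_i$, and $y-z$ is orthogonal to $\face(z)$. Move $y$ straight away from $z$ until $|y-z|=r_i$. It stays in its face, and now $D_i(y)=r_i$. By Lemma~\ref{lem:turn}(ii), the inequalities for $l<i$ still hold.

Each move is no longer than the original depth plus the length of the earlier moves. So we reach a point of depth zero after traveling at most $2^d$ times the original depth, and \eqref{eq:dense} applies.
\end{proof}

The next lemma is the heart of the analysis. If $p$ encroaches, we rotate it about a nearby face, toward the witness. The rotated point is closer to the witness and has small depth, so it can have moved only a little. This forces a face of higher dimension to be near $p$, and we repeat.

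\begin{lemma}\label{lem:prot}
After the first pass, $P$ is protected.
\end{lemma}

\begin{proof}
Suppose that $p\in P$ encroaches, with witness $x$ in a face $F$ and $(x,p)\subseteq G\ne F$. Then $|x-p|\le g(x)\le C$. If $y$ sees $x$, then $|x-p|\le|x-y|+g(y)$, and so
\begin{equation}\label{eq:gain}
|x-p|^2-|x-y|^2\le2Cg(y).
\end{equation}

We proceed in rounds. Round $i$ starts with $y_i\in F$ and $t_i$ such that $(y_i,p)\subseteq G$ and $|y_i-p|\le t_i$. Initially $y_0=x$ and $t_0=C$. Let $(H_i,z_i,R_i)$ be an anchor of $(p,t_i)$, let $j_i=\dim H_i$, and let $B_i=B(z_i,10R_i)$. This ball contains $[y_i,p]$. If $z_i=p$, then \eqref{eq:T} would give $F=G$. So $p\notin\Sigma_{j_i}$, and $r_{j_i}/2\le|p_{H_i}|\le R_i$ by \eqref{eq:moat}. Put
\[
\mu_i=\frac{|x_{H_i}|}{|p_{H_i}|},\qquad y_{i+1}=z_i+\frac{x_{H_i}}{\mu_i},\qquad t_{i+1}=\frac{r_{j_i}}{25L}\ge r_{j_i+1}.
\]
The next anchor has $R_{i+1}<r_{j_i}/2\le D_{j_i}(p)\le R_i$. Hence $j_{i+1}>j_i$. Also $z_{i+1}\in B_i$, so $H_i\le H_{i+1}$, and consequently $(y_{i+1})_{H_{i+1}}=x_{H_{i+1}}/\mu_i$. We prove by induction on $i$ that
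\begin{itemize}
\item[(a)] $\mu_i\ge r_{j_i}^3/4$;
\item[(b)] $y_{i+1}\in F$, $(y_{i+1},p)\subseteq G$, and $\mu_i|y_{i+1}-p|^2\le2Cg(y_{i+1})$;
\item[(c)] $D_l(y_{i+1})\ge r_l-2r_d$ for all $l\le j_i$.
\end{itemize}
These claims let the next round start. By (c), $\Delta(y_{i+1})\le2r_{j_i+1}$, so $g(y_{i+1})\le2Cr_{j_i+1}$ by Lemma~\ref{lem:push}. Then (a) and (b) give $|y_{i+1}-p|^2\le16C^2\gamma r_{j_i}^3\le t_{i+1}^2$. So the dimensions $j_i$ increase forever, which is the desired contradiction.

\emph{Claim (a) for $i=0$.} The point $z_0$ sees $x$. It has depth zero, since $D_{j_0-1}(z_0)\ge9R_0\ge1$. If $\mu_0<1/4$, then
\[
|x-p|^2-|x-z_0|^2=|p_{H_0}|^2-2\langle x_{H_0},p_{H_0}\rangle\ge|p_{H_0}|^2/2\ge r_{d-1}^2/8>2Cr_d,
\]
contrary to \eqref{eq:dense} and \eqref{eq:gain}.

\emph{Claim (a) for $i\ge1$.} Write $j=j_{i-1}$, $k=j_i$, $H=H_i$ and $b=|(y_i)_H|$. We show that
\begin{equation}\label{eq:b}
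b\ge r_j^3r_k^2/(256C^2).
\end{equation}
We may assume that $b<r_k/4$. Then $|y_i-p|\ge r_k/4$, so (a) and (b) of the previous round give $g(y_i)\ge r_j^3r_k^2/(128C)$. Let $w\in H$ be the projection of $y_i$, so that $\rho(y_i,w)=b$. For $l\le j$, claim (c) of the previous round gives $D_l(w)\ge r_l-2r_d-b$. For $j<l<k$, we have $D_l(w)\ge D_{k-1}(p)-2R_i\ge t_i\ge r_l$. Thus $\Delta(w)\le b+2r_d$, and Lemma~\ref{lem:push} gives $g(y_i)\le b+g(w)\le C(b+2r_d)$. Comparing the two bounds on $g(y_i)$ proves \eqref{eq:b}, because $r_d\le\gamma r_j^3r_k^2$. Finally, $|p_H|\le1$ and $r_k\le\gamma r_j^6$, so
\[
\mu_i=\frac{\mu_{i-1}b}{|p_H|}\ge\frac{r_j^6r_k^2}{1024C^2}\ge\frac{r_k^3}4 .
\]

\emph{Claim (b).} The vectors $(y_i)_{H_i}$ and $(y_{i+1})_{H_i}$ are positive multiples of each other, and $|y_{i+1}-z_i|=|p-z_i|\le R_i$. By \eqref{eq:T} and Lemma~\ref{lem:cone}, $[y_i,y_{i+1}]\subseteq F$ and $(y_{i+1},p)\subseteq G$.

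Next, $[y_l,y_{i+1}]\subseteq F$ for $l=i,i-1,\dots,0$. Indeed, if $[y_{l+1},y_{i+1}]\subseteq F$, then this segment has length at most $4R_l$, so it lies in $B_l$ and hence in $T_{H_l}F$. Replacing $y_{l+1}$ by $y_l$ keeps it in that cone by \eqref{eq:T}, and therefore in $F$. So $x=y_0$ sees $y_{i+1}$. With $y=y_{i+1}$ and $H=H_i$, we have $x_H=\mu_iy_H$ and $|y_H|=|p_H|$. Therefore
\begin{equation}\label{eq:rot}
|x-p|^2-|x-y|^2=2\mu_i\langle y_H,y_H-p_H\rangle=\mu_i|y-p|^2,
\end{equation}
and \eqref{eq:gain} completes the claim.

\emph{Claim (c).} For $l=j_i$, we have $D_l(y_{i+1})=|p_{H_i}|=D_l(p)$, and \eqref{eq:moat} applies. Let $l<j_i$, and note that $\rho(p,y_{i+1})\le2R_i$. If $2R_i\le r_l$, use \eqref{eq:moat} and Lemma~\ref{lem:turn}(ii) for the points $p$, $y_{i+1}$ and $z_i$. Otherwise $D_l(y_{i+1})\ge D_{j_i-1}(p)-2R_i\ge8R_i>r_l$.
\end{proof}

The second pass keeps $P$ protected, and it keeps $g\le Cu$.

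\begin{lemma}\label{lem:shape}
Algorithm~\ref{alg} outputs a Delaunay mesh whose aspect ratio is bounded by a constant.
\end{lemma}

\begin{proof}
List the points of $N(x)$ in order of insertion. The ball $B(v,f(v))$ about an input vertex $v$ is conical, so it contains no other input vertex. Hence every point in the list, except possibly the first, is a perturbed candidate. Let $p$ be a point after the first, and let $\sigma$ be the set of its predecessors, which is affinely independent by induction. As $x$ is equidistant from $\sigma$ and $p$,
\[
|p-c_\sigma|^2-R_\sigma^2=2\langle p-c_\sigma,\,x-c_\sigma\rangle .
\]
The vector $x-c_\sigma$ is orthogonal to $\aff\sigma$ and has length at most $C$. By \eqref{eq:pow}, the distance from $p$ to $\aff\sigma$ is at least $a^2/(4C)$. So $N(x)$ is affinely independent, and Lemma~\ref{lem:mesh} applies. Each $d$-simplex has diameter at most $2C$ and volume at least a positive constant, which bounds its aspect ratio.
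\end{proof}

\subsection{How the Moats Fill Up}

Let $S$ be the union of the sharp faces, with $\rho(\cdot,S)=\infty$ if there are none. Put $\kappa_1=\delta_1/2$, and $\kappa_k=\delta_k$ for $k\ge2$. Thus $\delta_k\ge(1+\eta)\sqrt2\,\kappa_{k-1}$ for all $k\ge2$.

\begin{lemma}\label{lem:fill}
After step $k$ of the second pass, every $y\in\Sigma_k$ with $\rho(y,S)\ge2kCL\,u(y)$ satisfies $g(y)\le(\kappa_k+o(1))u(y)$.
\end{lemma}

\begin{proof}
We use induction on $k$. Let $p=\pert(c)$, where $c$ is a needed candidate in a $k$-face $G$ and $\rho(p,y)\le1$. It suffices to show that $p$ does not encroach. For $k=1$, the lemma then follows from (C1). For $k\ge2$, by (C2) the point $y$ is within $o(1)$ of $\Sigma_{k-1}$, where induction applies, or within $o(1)$ of a candidate that was inserted or not needed.

Below, $g$ refers to the moment at which $c$ is examined. Let $(H,z,R)$ be an anchor of $(p,C)$. Since $\rho(y,z)\le CL+1$, the face $H$ is not sharp. All points used below lie within distance $4R$ of $z$, so Lemma~\ref{lem:cone} applies to them.

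Suppose that $\rho(p,w)\le C$, that $\nu$ is orthogonal to $E=\face(w)$ with $|\nu|\le C$, and that $w$ sees $w+\nu$. Then
\begin{equation}\label{eq:rect}
g(w+\nu)^2\le g(w)^2+|\nu|^2 .
\end{equation}
Indeed, let $q\in N(w)$, so that $[w,q)\subseteq E$. The rays in direction $\nu$ from the points of $[w,q)$ all start in the same face. They stay in its cone, as $H$ is not sharp. So the rectangle spanned by $[w,q]$ and $\nu$ lies in $\Omega$, and $w+\nu$ sees $q$.

Next, let $w$ be a frontier point of $G$ with $[p,w)\subseteq G$ and $|w-p|\le C$. We claim that
\begin{equation}\label{eq:front}
g(w)<|w-p|.
\end{equation}
For $k=1$ we have $g(w)=0$. For $k\ge2$, induction gives $g\le\kappa_{k-1}+o(1)$ at all such points. Let $w^*$ be the point of $\aff G\setminus G$ closest to $p$. It is one of these points, and $p-w^*$ is orthogonal to $\face(w^*)$. Since $c$ is needed, \eqref{eq:rect} gives
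\[
\delta_k^2-o(1)\le g(p)^2\le\kappa_{k-1}^2+|p-w^*|^2+o(1).
\]
So $|p-w|\ge|p-w^*|\ge(1+\eta)\kappa_{k-1}-o(1)$, which proves \eqref{eq:front}.

Now suppose that $p$ has a witness $x$, with $(x,p)\subseteq G'$ and $x\notin G'$. Write $x-p=\tau+\nu$, where $\tau$ is parallel and $\nu$ is orthogonal to $G$. As long as $[p,p+s\tau]\subseteq G$, with $s\le1$, the points $p+s\tau+s'\nu$ with $0<s'\le1$ lie in $G'$. This holds for small $s'$ by \eqref{eq:T}, and then for all $s'$ because $H$ is not sharp. As $x\notin G'$, there is a first $s\in(0,1]$ for which $w=p+s\tau\notin G$. By continuity, $w$ sees $w+s\nu$. Now \eqref{eq:rect} and \eqref{eq:front} give $g(w+s\nu)<s|x-p|$. But $w+s\nu=p+s(x-p)$, so $g(x)<|x-p|$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:ratio}
An output $d$-simplex whose circumcenter $x$ has $\rho(x,S)\ge2dCL\,u(x)$ has radius-edge ratio at most $\beta$.
\end{lemma}

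\begin{proof}
The circumradius is $g(x)\le\delta_d+o(1)$. As $\delta_d<\beta\delta_1$, it suffices to show that each edge $pq$ of the simplex has length at least $\delta_1-o(1)$. Say that $q$ was inserted after $p$. If $q\notin\Sigma_1$, the bound holds because its candidate was needed. If $q\in\Sigma_1$ and $p\notin\Sigma_1$, then $p$ comes from the first pass, and \eqref{eq:moat} applies. If both lie on one closed input edge, (C1) applies.

In the remaining case $p,q\in\Sigma_1$, and an anchor of $(p,2)$ shows that they lie on two different input edges with a common endpoint $z$, where $\rho(x,z)\le2L+1$. As $p$ sees $q$, the planar sector $pzq$ is covered by the tangent cones at $z$. If $\varphi$ is its angle, then
\begin{equation}\label{eq:angle}
|p-q|\ge2\sin(\varphi/2)\min\{|p-z|,|q-z|\}\ge2\sin(\varphi/2)\,(\delta_1-o(1)).
\end{equation}
If $\varphi<90^\circ$, the ray in the sector that leaves $p$ orthogonally to its edge would cross the cone of the other edge. Since $z$ is not sharp, $\varphi\ge90^\circ$, and we are done.
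\end{proof}

\subsection{Small Angles in the Plane}

For $d=2$ no moats are required. The \emph{planar variant} of the algorithm makes a single pass, and inserts $\pert(c)$ for every needed candidate $c$. Let $\theta$ be the smallest angle inside $\Omega$ between two edges with a common endpoint.

\begin{lemma}\label{lem:plane}
Lemmas~\ref{lem:shape} and~\ref{lem:ratio} hold for the planar variant. Moreover, every angle $\alpha$ of its output satisfies $\sin\alpha\ge\min\{1/2,\sin(\theta/2)\}/(1+\eta)-o(1)$.
\end{lemma}

\begin{proof}
A witness always lies in $\Sigma_1$, and after step $k=1$ we have $g\le\delta_1/2+o(1)$ there. Suppose that at this moment some $p\in P$ has a witness $x$, necessarily on an edge $F$. Take an anchor $(H,z,R)$ of $(p,1)$. As in Lemma~\ref{lem:prot}, $z\ne p$. So $z$ is a common endpoint of $F$ and of another edge, which contains $p$.

Let $y\in F$ have $|y-z|=|p-z|$. By \eqref{eq:T}, $y$ sees $p$. The conical ball $B(p,|p-z|/K)$ misses $F$, so $|y-p|\ge\delta_1/(2K)$. Also $|x-z|\ge g(x)\ge|x-p|$, so $|x-z|/|p-z|\ge1/2$. The computations \eqref{eq:gain} and \eqref{eq:rot} now bound $g(y)$ below by a positive constant independent of $\eps$. However, $p$ is the $i$th point from $z$ on its edge, with $i$ bounded independently of $\eps$. By (C1), the $i$th point on $F$ is within $o(1)$ of $y$. This contradiction shows that $P$ is protected.

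In step $k=2$, a point $p$ with a witness $x$ would have $g(p)\le2g(x)\le\delta_1+o(1)$, so its candidate would not be needed. Thus $P$ stays protected, and by (C2) it ends with $g\le\delta_2+o(1)$ everywhere. The proofs of Lemmas~\ref{lem:shape} and~\ref{lem:ratio} now apply. The latter, with $\varphi\ge\theta$ in \eqref{eq:angle}, shows that all mesh edges have length at least $\min\{1,2\sin(\theta/2)\}\delta_1-o(1)$. The law of sines gives the last claim.
\end{proof}

\section{Efficient Algorithm Using a Quadtree}\label{sec:qt}

From now on, $\Omega$ is assumed to have some mesh of aspect ratio at most $A$. The algorithm knows the constant $A$, but not the mesh. Translate and scale so that $\Omega\subseteq[0,1]^d$ and $\Omega$ has diameter at least $1$. A \emph{cell} $Q$ is a closed dyadic subcube of $[0,1]^d$. Its side is $s(Q)$, and $\lambda Q$ is its concentric dilate by $\lambda$.

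We maintain a \emph{balanced} quadtree: leaves that touch differ in side by a factor of at most two, and they point to each other. Before splitting a leaf, we recursively split the larger leaves that touch it. This costs $O(1)$ time per split. A leaf $Q$ and its neighbors cover all points of $[0,1]^d$ within distance $s(Q)/2$ of $Q$.

The tree is refined according to two constants $k_0$ and $K$, fixed below, which depend only on $d$ and $A$.

\begin{defn}
A cell $Q$ is \emph{simple} if it meets at most $k_0$ faces and, for each $z\in Q$ in a $j$-face, the ball $B(z,\min\{s(Q)/4,D_{j-1}(z)\}/K)$ is conical.
\end{defn}

We split a cell only if it is not simple, or to keep the balance.

\subsection{Counting the Cells}

\begin{lemma}\label{lem:fat}
Put $n_0=\lceil3A\rceil^d$ and $K=(dA+2)^{n_0}$. Consider a mesh of aspect ratio at most $A$, a point $z$ in a $j$-face $H$, and $s>0$. Suppose that all $d$-simplices within Euclidean distance $2s$ of $z$ have diameter at least $dAs$. Then
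\begin{itemize}
\item[(i)] $B(z,2s)$ meets at most $2^{d+1}n_0$ faces;
\item[(ii)] $B(z,s)$ contains a Euclidean ball of radius $s/(2A)$;
\item[(iii)] $B(z,\min\{s/4,D_{j-1}(z)\}/K)$ is conical.
\end{itemize}
\end{lemma}

\begin{proof}
Shrink each of these simplices to diameter $s$, about its point closest to $z$. This gives disjoint open balls of radius $s/A$ within distance $3s$ of $z$. So there are at most $n_0$ such simplices, which proves (i). Shrinking a simplex that contains $z$ to diameter $s/2$ proves (ii).

For (iii), let $y$ lie in the ball and put $t=\rho(z,y)$. Along a shortest path, choose points $z=x_0,\dots,x_l=y$, with $l\le n_0$, such that $x_{i-1}$ and $x_i$ lie in a common $d$-simplex $\sigma_i$. (Let $x_i$ be the last point of the path in $\sigma_i$.) Write $\langle x\rangle$ for the smallest closed simplex containing $x$. We find points
\[
w_i\in\langle z\rangle\cap\langle x_i\rangle\qquad\text{with}\qquad|w_i-x_i|+t\le(dA+2)^it,
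\]
starting with $w_0=z$. Both $w_{i-1}$ and $x_i$ lie in $\sigma_i$, at distance $e\le(dA+2)^{i-1}t<s$. If $\sigma_i$ has diameter $D$, its barycentric coordinates are $(A/D)$-Lipschitz. So the coordinates of $w_{i-1}$ at the vertices outside $\langle x_i\rangle$ sum to at most $dAe/D<1$. Set them to zero and renormalize. The resulting point $w_i$ lies in $\langle w_{i-1}\rangle\cap\langle x_i\rangle$ and is within $dAe$ of $w_{i-1}$, as required.

The last point $w=w_l$ lies in $\langle z\rangle\subseteq\overline H$, and $\rho(z,w)=|z-w|\le Kt<D_{j-1}(z)$. So $w\in H$. Since $w\in\langle y\rangle$, either $w=y$ or $(w,y]\subseteq\face(y)$. Hence $y\in T_H\face(y)$.
\end{proof}

For the analysis, fix any mesh $M$ of $\Omega$ with aspect ratio at most $A'$, where $A'\ge A$, and let $m^*$ be its size. Constants in the analysis may depend on $A'$, but the algorithm does not. For a large constant $\lambda\ge3$, call a cell $Q$ \emph{busy} if $\lambda Q$ meets a $d$-simplex of $M$ of diameter at most $\lambda s(Q)$.

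\begin{lemma}\label{lem:busy}
For suitable $k_0=k_0(d,A)$ and $\lambda=\lambda(d,A')$, only busy cells are split.
\end{lemma}

\begin{proof}
If $Q'$ touches $Q$ and has twice its side, then $\lambda Q\subseteq\lambda Q'$. So balancing preserves the claim, and it suffices to show that a cell $Q$ that is not busy is simple.

Let $s=s(Q)$ and $z\in Q\cap\Omega$. If $\lambda$ is large, Lemma~\ref{lem:fat}(iii) applies to $M$, with $A'$ for $A$ and with a large multiple of $s$ for $s$, at all points within a large multiple of $s$ from $z$. The proof of Lemma~\ref{lem:anchor} then gives a conical ball $B(z',10R)$ with $\rho(z,z')\le R$ and $R\ge2s$.

Consider the homothety with center $z'$ and a tiny ratio $\omega$, and let $\tilde z$ be the image of $z$. By Lemma~\ref{lem:cone}, it maps $B(z,2s)$ onto $B(\tilde z,2\omega s)$. It preserves faces and scales the distances from $z$. For tiny $\omega$, Lemma~\ref{lem:fat} applies to $\tilde z$, $\omega s$ and the mesh of aspect ratio at most $A$. Scaling back, (i)--(iii) hold for $z$ and $s$, with the constants belonging to $A$.

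Part (iii) is the second condition for simplicity. For the first, take a maximal subset of $Q\cap\Omega$ with pairwise $\rho$-distances at least $2s$. By (ii) and a volume count in $3Q$, its size is bounded in terms of $d$ and $A$. The balls of radius $2s$ about its points cover $Q\cap\Omega$, so (i) gives $k_0$.
\end{proof}

\begin{lemma}\label{lem:count}
There are $O(m^*)$ busy cells. Hence the quadtree always has $O(m^*)$ nodes.
\end{lemma}

\begin{proof}
The interior of $\Omega$ is connected. So there is a closed tour through all $d$-simplices of $M$, with at most $2m^*$ visits, in which consecutive simplices share a facet. Consecutive diameters differ by a factor of at most $A'$, and all diameters add up to at least $1$.

Let $Q$ be busy, with side $s$. Start at a simplex that makes it busy, and follow the tour until the diameters first add up to at least $s$. The simplices visited have diameter $O(s)$ and lie within distance $O(s)$ of $Q$. Charge $D/s$ to each of these visits, where $D$ is the diameter of the simplex. Thus $Q$ hands out a charge of at least $1$. A visit of diameter $D$ is charged by $O(1)$ cells of each side $s$, and only when $D=O(s)$. Its total charge is a geometric series with sum $O(1)$.
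\end{proof}

\subsection{Inserting the Faces}

We search for only one vertex in each component of $\Sigma_1$. Every other face is reached by walking from a face that has already been located.

\begin{lemma}\label{lem:build}
A balanced quadtree whose leaves are all simple can be built in $O(m^*+h\log h)$ time, together with a constant-size description of the faces inside each leaf.
\end{lemma}

\begin{proof}
Every face contains an open simplex of $M$, so the input has size $O(m^*)$. Find the components of $\Sigma_1$, and pick a representative vertex in each.

\emph{Locating the representatives.} We first build the unbalanced quadtree in which a cell is split if it holds more than $k_0$ representatives. Such a cell is not simple. We use the standard technique of \cite{CK95}. Keep the points in $d$ sorted linked lists, and perform each split by halvings, one coordinate at a time. Scanning a list from both ends finds the lighter half in time proportional to its number of points plus one. Detach that half and continue in the heavier one, until a leaf is reached or at most half of the points remain. Then distribute copies of the sorted lists among the parts in one pass, and recurse. Each point takes part in $O(1+\log h)$ calls, so the time is $O(m^*+h\log h)$. Repeat these splits in the balanced tree.

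When a representative is needed later, we descend from its leaf of the unbalanced tree to its current leaf. At most $k_0$ descents pass through any node, so they cost $O(m^*)$ in total.

\emph{Walking.} We insert the vertices and edges by a graph search from the representatives, each edge after its two endpoints. The remaining faces follow in order of dimension. Each leaf lists the inserted faces that meet it, and each inserted face points to one such leaf. A leaf also stores the arrangement cut out in it by the hyperplanes defining the affine hulls of the listed faces. By induction on dimension, each relatively open piece of this arrangement lies inside an inserted face or is disjoint from all of them, and we label it accordingly. After each insertion we split leaves until all lists have length at most $k_0$. So no list exceeds $k_0+1$, and each split takes $O(1)$ time.

An edge is traced through the leaves from an endpoint that is already inserted. This also locates its other endpoint. A $k$-face $F$ with $k\ge2$ is traced by a flood fill, starting at its given frontier face and going in the given direction. In each leaf examined, we add the hyperplanes of $F$ to the arrangement. We spread to all adjacent unlabeled pieces in $\aff F$, in the same leaf or a neighboring one. The frontier of $F$ is already labeled and $F$ is connected, so the fill reaches exactly the pieces of $F$.

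In all cases, the work is $O(1)$ for each leaf whose list gains the face. A node gains at most $k_0+1$ faces while it is a leaf. So the total work is $O(m^*)$.

\emph{Testing.} Inside a leaf $Q$ and its neighbors, $\Omega$ is now a known union of $O(1)$ convex polytopes of constant complexity. A shortest path meets each of them in a segment, if at all. So a shortest path from $Q$ of length less than $s(Q)/2$ has $O(1)$ links. Statements about faces, tangent cones and distances in this range are therefore first-order formulas of constant size over the reals. By quantifier elimination \cite{Tar51}, each is a fixed Boolean combination of polynomial inequalities in the data, and takes $O(1)$ time to decide. In particular, we can test a leaf for simplicity in $O(1)$ time. We test all leaves, including new ones, and split those that fail. By Lemma~\ref{lem:count} this takes $O(m^*)$ time.
\end{proof}

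\subsection{Implementation Details}\label{sec:impl}

Define
\[
f(x)=\frac1{4K}\min_{Q}\bigl(s(Q)+2\dist(x,Q)\bigr),
\]
where $Q$ ranges over the leaves and $\dist$ is Euclidean. For $x$ in a leaf $Q$, the minimum is attained at $Q$ or a neighbor, and $s(Q)/(8K)\le f(x)\le s(Q)/(4K)$. Since the leaves are simple, $f$ is a sizing function with constant $K$. Given the leaf of $x$, it is evaluated in $O(1)$ time.

To place the candidates on an edge, let $n_1=\lceil\eps^{-1/2}\rceil$. March from an endpoint $v$ in steps of $\delta_1u$, with $u$ taken at the current point. Stop when the remaining length is at most $n_1\delta_1u$, and cut the remainder into $n_1$ equal pieces. The edge has length at least $f(v)=u(v)/\eps$, so at least one step is made. Over the last step and the remainder, $u$ varies by a factor of $1+O(\sqrt\eps)$. This gives (C1).

For a leaf $Q$ and a $k$-face $G$ meeting it, with $k\ge2$, take a grid of $O(1)$ points that comes within $\eps^2s(Q)/(8K)$ of every point of $Q$. Project onto $\aff G$ the grid points that are at most this far from it. Keep the projections $c$ that lie in $G$ and satisfy $D_{k-1}(c)\ge\sqrt\eps\,u(c)$. Then (C2) follows from Lemma~\ref{lem:cone}. Each leaf receives $O(1)$ candidates, which gives (C3).

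We store each point of $P$ in a leaf containing it. The perturbation and all tests of Algorithm~\ref{alg} for a candidate $c$ involve only the leaf of $c$ and its neighbors. For the encroachment test this holds because $g\le Cu$ after the first pass. So each takes $O(1)$ time, as in Lemma~\ref{lem:build}.

It remains to report the mesh. Its $d$-simplices are the sets $N(x)$ with $d+1$ elements. For each leaf $Q$, we try all $(d+1)$-tuples of points stored in $Q$ and its neighbors. We keep a tuple if its circumcenter $x$ lies in $Q\cap\Omega$ and the tuple equals $N(x)$. Duplicates and adjacencies are resolved among nearby leaves. All this takes $O(1)$ time per leaf.

\subsection{Analysis}

We have shown that, for every mesh $M$ of aspect ratio at most $A'$ and size $m^*$, the algorithm takes $O(m^*+h\log h)$ time and outputs $m=O(m^*)$ simplices. The second bound is size-optimality. By Lemma~\ref{lem:shape} we may take $M$ to be the output itself, so the running time is $O(m+h\log h)$. By \eqref{eq:lfs}, the distance $2dCL\,u(x)$ in Lemma~\ref{lem:ratio} is at most $\zeta\,\lfs(x)$ for any given $\zeta>0$, once $\eps$ is small. Together with Lemma~\ref{lem:plane} for small $\eta$, this proves our result.

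\begin{theorem}\label{thm:main}
Fix $d\ge2$, $A$, $\beta>2^{(d-2)/2}$ and $\zeta>0$. Let $\Omega\subset\R^d$ be a domain that has a mesh of aspect ratio at most $A$, and whose vertices and edges form a graph with $h$ components. One can compute deterministically, in $O(m+h\log h)$ time, a Delaunay mesh of $\Omega$ of size $m$ with the following properties.
\begin{itemize}
\item[(a)] Its aspect ratio is bounded by a constant.
\item[(b)] Every $d$-simplex with radius-edge ratio above $\beta$ has its circumcenter $x$ within distance $\zeta\,\lfs(x)$ of a sharp face. If no face is sharp, all radius-edge ratios are at most $\beta$.
\item[(c)] For every $A'$, every mesh of $\Omega$ with aspect ratio at most $A'$ has size at least a constant times $m$.
\end{itemize}
For $d=2$, one can also ensure that all angles are at least $\min\{30^\circ,\theta/2\}-\zeta$, where $\theta$ is the smallest input angle inside $\Omega$. The constants depend only on $d$, $A$, $\beta$ and $\zeta$, and in (c) also on $A'$.
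\end{theorem}

The term $m$ is needed to write the output. The other term is needed as well. We assume, as usual, that the output records the adjacencies of the mesh and links each input vertex to its copy.

\begin{lemma}
In the algebraic computation tree model, computing a size-optimal mesh of bounded aspect ratio takes time at least a constant times $h\log h$, even on inputs with $m=O(h)$.
\end{lemma}

\begin{proof}
Take the unit cube with a regular grid of $O(h)$ small cubes. Let $h-1$ fixed interior grid points be isolated vertices, listed in an unknown order. Triangulating the grid shows that $m=O(h)$. Each small cube meets $O(1)$ output simplices of larger diameter, and every other output simplex meets $O(1)$ small cubes. So, by walking from a corner along a spanning tree of the output edges, we locate all mesh vertices in the grid with $O(h)$ further operations. This reveals the order. The extended tree thus has at least $(h-1)!$ leaves, and the bound on its depth follows.
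\end{proof}

\section{Conclusions}\label{sec:conc}

Theorem~\ref{thm:main} extends the optimal running time of \cite{HU05,MPS11} from point sets to all polyhedral domains that admit a well-shaped mesh. It also shows that the logarithmic factor is paid only once per component of the input.

The result is theoretical. The constants are very large and grow quickly with $d$ and $A$, and the inserted points are not the off-centers that make the meshes of \cite{HU05} small in practice. It would be useful to drive a practical refinement rule with the quadtree of Section~\ref{sec:qt}.

Two questions about quality remain. Our bound on the aspect ratio is a function of $A$ that is far from linear, whereas Mitchell and Vavasis \cite{MV00} come within a constant factor of the best aspect ratio without the Delaunay property. We do not know whether their guarantee can be combined with ours. For inputs without sharp faces, we reach every radius-edge bound $\beta>1$ in the plane, and we do not know whether the same is possible for $d\ge3$.

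\begin{table}[h]
\centering
\begin{tabular}{|l||l|l|}
\hline
Symbol & Value & Meaning\\
\hline\hline
$\rho$ & & shortest-path distance in $\Omega$\\
$D_j$, $g$ & & $\rho$-distance to $\Sigma_j$ and to $P$\\
$A$ & & aspect ratio attained by some mesh of $\Omega$\\
$K$ & $(dA+2)^{n_0}$ & constant of the sizing function $f$\\
$L$ & $(10K+1)^d$ & largest ratio $R/t$ in an anchor\\
$u$ & $\eps f$ & local unit of length\\
$C$ & $2^d+1$ & bound on $g/u$ after the first pass\\
$\gamma$ & $(100CL)^{-2}$ & factor in the moat widths\\
$r_j$ & $r_0=1,\ r_{j+1}=\gamma r_j^6$ & moat widths ($r_d$ is the tolerance)\\
$\delta_k$ & $\delta_d=r_d/4$ & spacing of the points in $k$-faces\\
\hline
\end{tabular}
\caption{Summary of notation.}
\end{table}

\end{document}
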